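\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\title{Novikov--Shubin invariants of K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[subsection]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\ba}{\mathbf a}
\newcommand{\db}{\bar\partial}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}_\Gamma}

\begin{document}
\maketitle

\begin{abstract}
Lott and L\"uck conjectured that the Novikov--Shubin invariants of a closed
manifold are positive. In other words, on a Galois covering, the Von Neumann
dimension of the part of the spectrum of the Laplacian lying in $(0,\lambda]$
should be bounded by a power of $\lambda$. Grabowski showed that this is false
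in general.

We prove it for compact K\"ahler surfaces, with no assumption on the Galois
group: the dimension is $O(\lambda^{1/16})$ in every degree. The same bound
holds for $1$-forms on compact K\"ahler manifolds of any dimension. Hence
K\"ahler surfaces are of determinant class, and the second Novikov--Shubin
invariant of a K\"ahler group is at least $1/8$.

The proof is a Castelnuovo--de Franchis theorem for forms which are only
almost holomorphic. An excess of small eigenvalues produces a holomorphic
$1$-form of rank one with values in a flat Hilbert bundle. Using its
foliation, we find an infinite subgroup of the Galois group which almost fixes
a reproducing kernel. This bounds the Von Neumann dimension.
\end{abstract}

\section{Introduction}

The $L_2$ cohomology of an infinite covering of a compact manifold is usually
not Hausdorff, and the defect is measured by the spectrum of the Laplacian
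near zero \cite{NS}, \cite{GS}. Let $\tilde X\to X$ be a Galois covering with
group $\Gamma$. Write $N_k(\lambda)$ for the $\Gamma$-dimension, in the sense
of Atiyah \cite{Ati}, of the space of $k$-forms on $\tilde X$ whose spectrum
lies in $(0,\lambda]$.

J.~Lott and W.~L\"uck conjectured that $N_k(\lambda)$ is bounded by a positive
power of $\lambda$. This is the positivity half of the conjecture on
Novikov--Shubin invariants in \cite[\S7]{LL} and
\cite[Conj.~2.82]{Luc}.\footnote{Known cases include abelian groups
\cite{Lot}, free groups \cite{Sau}, and the universal coverings of
$3$-manifolds \cite{LL} and of locally symmetric spaces \cite{Olb}. For sofic
groups there is a bound $O(1/|\log\lambda|)$, see \cite{ES}. Open problems on
$L_2$ invariants are surveyed in \cite{KKL}.} \L.~Grabowski \cite{Gra}
disproved it. His examples show that the bound fails for Galois coverings of
closed symplectic $4$-manifolds.\footnote{He constructs elements
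$S\in\mathbb Z\Gamma$ whose Novikov--Shubin invariant is zero. Take a wedge of
circles mapping to generators of $\Gamma$, add a circle $t$ mapping to $1$,
and attach a $2$-cell along a product of conjugates of $t^{\pm1}$ with Fox
derivative $S$. The second invariant of this complex is zero. It depends only
on the homomorphism from the fundamental group to $\Gamma$, and every finitely
presented group is the fundamental group of a symplectic $4$-manifold
\cite{Gom}.}

For K\"ahler manifolds, M.~Gromov \cite{Gro2} obtained a spectral gap when the
K\"ahler form has a bounded primitive on $\tilde X$. Without such a hypothesis
there need not be a gap. The kernel of the Laplacian on $1$-forms is still
well understood, since it comes from a fibration over a curve \cite{Gro1},
\cite{ABR}. Here we treat the spectrum just above the kernel. Let $X$ be a
compact K\"ahler manifold and let $\Gamma$ be any quotient of $\pi_1(X)$. We
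prove:
\begin{enumerate}
\item $N_1(\lambda)=O(\lambda^{1/16})$ as $\lambda\to0$.
\item If $X$ is a surface, $N_k(\lambda)=O(\lambda^{1/16})$ for every $k$.
All Novikov--Shubin invariants of $\tilde X$ are at least $1/8$.
\item If $X$ is a surface, the de Rham and Dolbeault complexes of $\tilde X$
are of determinant class in the sense of \cite{BFKM}.
\item The second Novikov--Shubin invariant of a K\"ahler group is at
least~$1/8$.
\end{enumerate}

The last three statements follow formally from the first, whose proof is
arranged as follows.

Section 2 fixes notations. It reduces the problem to bounding the dimension
$\nu(\lambda)$ of a space $E_\lambda$ of almost holomorphic $1$-forms.

Section 3 shows, by an approximate Hodge index inequality, that the exterior
product of two such forms is small. This is a quantitative version of the cup
product lemma of \cite{Gro1}, \cite{ABR}. We then assemble an orthonormal
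basis of $E_\lambda$ into one form with values in a Hilbert space. If
$\nu(\lambda)$ is too large, these forms have a holomorphic limit of rank one.
Holomorphic forms with values in Hilbert spaces, obtained as limits, go back
to N.~Mok \cite{Mok} and to N.~Korevaar and R.~Schoen \cite{KS}.

Section 4 deals directly with the coverings that come from a curve.

Section 5 studies the limit form for the other coverings. As in several
factorization theorems for K\"ahler groups (see for instance \cite{DP}), we
let the fundamental group act on a Riemann surface of leaves. A dense action
on the disc is excluded by means of free subgroups close to the identity, an
idea of Y.~Carri\`ere and \'E.~Ghys \cite{CG}. Forms with values in a line
bundle are handled by the theory of Green--Lazarsfeld sets \cite{GL},
\cite{Bea}, \cite{Sim}, \cite{Cam}, \cite{Wan}.

Section 6 returns from the limit to the spaces $E_\lambda$ and concludes. The
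limit serves only to choose a cycle on which a certain line bundle is trivial,
so no rate of convergence is needed.

The exponent $1/16$ is presumably not the best one. An infinite cyclic
covering of a torus shows that it cannot exceed $1/2$. We prove nothing about
the rationality half of the conjecture, nor about $N_k$ for $2\le k\le 2n-2$
in complex dimension $n\ge3$.

\section{Conventions, Notations}

\subsection{Generalities}

Throughout, $(X,\omega)$ is a compact connected K\"ahler manifold of dimension
$n$. We put $\Pi=\pi_1(X)$, fix a surjection $\rho:\Pi\to\Gamma$, and denote
the associated covering by $\tilde X$. There is nothing to prove for a finite
covering, so \emph{$\Gamma$ is assumed infinite}.

The parameter $\lambda$ lies in $(0,1]$. The letters $C,c$ denote positive
constants which may change from line to line. They depend on $X$, on $\rho$
and on auxiliary choices, but never on $\lambda$. For forms, $\|\cdot\|$ is
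the $L_2$ norm.

A \emph{fibration} is a surjective holomorphic map with connected fibres onto
a compact Riemann surface.

If $V$ is a unitary representation of $\Gamma$, we identify forms on $X$ with
values in the associated flat bundle and equivariant $V$-valued forms on
$\tilde X$. In particular, $L_2$ forms on $\tilde X$ are forms on $X$ with
values in $l^2\Gamma$. For $s,s'\in V$, we write $|s\wedge s'|$ for the number
$(|s|^2|s'|^2-|\langle s,s'\rangle|^2)^{1/2}$.

\subsection{Spectral density functions}

Our reference for $\Gamma$-dimension and $\Gamma$-trace is \cite{Luc}. The
Laplacian $\Delta$ of $\tilde X$ commutes with $d$, with the Hodge star, with
$\omega\wedge\cdot$ and its adjoint $\Lambda$, and with the decomposition into
types. A form \emph{has spectrum in} an interval $I$ if it lies in the image
of $1_I(\Delta)$.

Let $G_p(\lambda)$ be the $\Gamma$-dimension of the space of coclosed
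$(p-1)$-forms with spectrum in $(0,\lambda]$. The Hodge decomposition and the
Hodge star give
\begin{equation}\label{dual}
N_k=G_k+G_{k+1},\qquad G_1=N_0,\qquad G_p=G_{2n+1-p}.
\end{equation}
The $p$-th Novikov--Shubin invariant is
$\alpha_p=\liminf_{t\to0}\log G_p(t^2)/\log t$. It is taken to be infinite if
$G_p$ vanishes near zero. Up to a dilation of the variable, $G_p$ can also be
computed near zero from the cellular cochain complex \cite{Efr},
\cite[Th.~2.68]{Luc}.

\paragraph{Two standard estimates}
Since $\tilde X$ is noncompact and has bounded geometry, its heat kernel on
functions is at most $Ct^{-1/2}$ for $t\ge1$ \cite{CF}. So for $\mu\le1$ the
kernel of $1_{[0,\mu]}(\Delta)$ on functions is bounded by $C\mu^{1/2}$.
Therefore
\begin{equation}\label{heat}
N_0(\mu)\le C\mu^{1/2},\qquad
\|1_{[0,\mu]}(\Delta)f\|^2\le C\mu^{1/2}\|f\|_{L_1}^2 .
\end{equation}
If a form $\alpha$ has spectrum in $[0,1]$, elliptic regularity gives, for
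every compact $K\subset\tilde X$ and every $m$,
\begin{equation}\label{ell}
\sum_{\gamma\in\Gamma}\|\alpha\|^2_{C^m(\gamma K)}\le C_{K,m}\|\alpha\|^2 .
\end{equation}

\paragraph{The spaces $E_\lambda$}

\begin{defi}
$E_\lambda$ is the space of coclosed $(1,0)$-forms on $\tilde X$ with spectrum
in $(0,\lambda]$, and $\nu(\lambda)=\dim_\Gamma E_\lambda$.
\end{defi}

A form $\alpha\in E_\lambda$ satisfies $\|d\alpha\|\le\lambda^{1/2}\|\alpha\|$
and is orthogonal to all closed $L_2$ forms. Among the $(1,0)$-forms with
spectrum in $(0,\lambda]$, the orthogonal complement of $E_\lambda$ is the
closure of the image under $\partial$ of the functions with spectrum in
$(0,\lambda]$. Hence
\begin{equation}\label{reduc}
N_1(\lambda)=2\nu(\lambda)+2N_0(\lambda).
\end{equation}
On a curve, a coclosed $(1,0)$-form is holomorphic, so $E_\lambda=0$. From now
on $n\ge2$.

\begin{lem}\label{finite}
Let $X_1\to X$ be a connected finite \'etale covering. Let $\nu_1$ be the
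function attached to $X_1$ and to the restriction of $\rho$. Then
$\nu\le\nu_1$.
\end{lem}
\begin{proof}
The group $\Gamma_1=\rho(\pi_1X_1)$ has finite index in $\Gamma$, and
$\tilde X_1\to\tilde X$ is a finite covering. Pull-back is a multiple of an
isometry and commutes with $\Delta$, $d^*$ and $\Gamma_1$. So
$\dim_\Gamma E_\lambda\le\dim_{\Gamma_1}E_\lambda\le\nu_1(\lambda)$.
\end{proof}

\subsection{Periods}

Fix a finite presentation of $\Pi$, and smooth loops representing the
generators. A \emph{cochain} $u$ assigns an element of $l^2\Gamma$ to each
generator. It extends to the free group by the rule $u(xy)=u(x)+x\cdot u(y)$,
and $\delta u$ denotes the list of its values on the relators. Thus
$\ker\delta$ is the space of cocycles of $\Pi$.

Integrating an $l^2\Gamma$-valued $1$-form $\alpha$ along the loops gives a
cochain $p(\alpha)$. Its coordinates are the integrals of $\alpha$ along the
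lifts of the loops to~$\tilde X$.

\begin{lem}\label{periods}
For $\lambda$ small enough and $\alpha\in E_\lambda$,
\[
\|p(\alpha)\|\le C\|\alpha\|,\quad
\|\delta p(\alpha)\|\le C\lambda^{1/2}\|\alpha\|,\quad
\dist(p(\alpha),\ker\delta)\ge c\|\alpha\| .
\]
\end{lem}
\begin{proof}
Let $\|\alpha\|=1$. By (\ref{ell}), as $l^2\Gamma$-valued forms, $\alpha$ is
bounded by $C$ and $d\alpha$ by $C\lambda^{1/2}$. This gives the first
inequality and, by Stokes' formula, the second.

Let $z$ be a cocycle and $e=\|p(\alpha)-z\|$. With a partition of unity one
builds a smooth closed $l^2\Gamma$-valued form $\zeta$ such that $p(\zeta)=z$.
Put $\beta=\alpha-\zeta$. Cover $X$ by finitely many small balls $U_i$, and
join their centres to the base point by fixed paths. Define a section $w_i$
on $U_i$ by integrating $\beta$ along the path and then along radii. Since
$d\beta=d\alpha$, we have $|dw_i-\beta|\le C\lambda^{1/2}$.

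On $U_i\cap U_j$, the difference $w_i-w_j$ is the integral of $\beta$ along a
loop. This loop can be deformed to a word of bounded length in the generators
by a homotopy of bounded area. So $|w_i-w_j|\le C(e+\lambda^{1/2})$. Gluing
the $w_i$ with a partition of unity, we get a section $w$ with
$|dw-\beta|\le C(e+\lambda^{1/2})$. As $\alpha$ is orthogonal to the closed
form $\zeta+dw$, it follows that $1\le C(e+\lambda^{1/2})$.
\end{proof}

\section{Almost holomorphic forms}

\subsection{Exterior products}

\begin{prop}\label{wedge}
Let $\alpha,\beta$ be smooth $(1,0)$-forms on $\tilde X$. Suppose that their
$L_2$ and $L_\infty$ norms are at most $1$, and that those of
$d\alpha,d\beta$ are at most $\lambda^{1/2}$. Then
$\sup|\alpha\wedge\beta|\le C\lambda^{1/8}$.
\end{prop}
\begin{proof}
For real $2$-forms put $Q(x,y)=\int_{\tilde X}x\wedge y\wedge\omega^{n-2}$.
This symmetric form is represented by a bounded operator commuting with
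$\Delta$. Let $\Theta=i\alpha\wedge\bar\alpha+i\beta\wedge\bar\beta$. Then
\[
\|\Theta\|_{L_1}+\|\Theta\|\le C,\qquad \|d\Theta\|\le C\lambda^{1/2},\qquad
Q(\Theta,\Theta)=c\|\alpha\wedge\beta\|^2 .
\]
Put $\mu=\lambda^{1/2}$ and write $\Theta=\Theta'+\Theta''$, where $\Theta'$
has spectrum in $[0,\mu]$ and $\Theta''$ in $(\mu,\infty)$. The two terms are
orthogonal for $Q$.

The form $\Theta'$ is real of type $(1,1)$, and $Q$ is negative on primitive
forms of this type. By (\ref{heat}),
\[
Q(\Theta',\Theta')\le C\|\Lambda\Theta'\|^2
=C\|1_{[0,\mu]}(\Delta)\Lambda\Theta\|^2\le C\mu^{1/2}.
\]
Next, $\Theta''=dx+y$ with $x=d^*\Delta^{-1}\Theta''$ and
$y=d^*\Delta^{-1}d\Theta''$. The forms $dx$ and $y$ are orthogonal in $L_2$,
so both have norm at most $C$. Moreover $\|y\|\le\mu^{-1/2}\|d\Theta\|$.
Stokes' formula on the complete manifold $\tilde X$ gives $Q(dx,dx)=0$. Hence
$Q(\Theta'',\Theta'')\le C(\lambda/\mu)^{1/2}$.

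Adding up, $\|\alpha\wedge\beta\|^2\le C\lambda^{1/4}$. Finally
$|\db(\alpha\wedge\beta)|\le C\lambda^{1/2}$, and the Bochner--Martinelli
formula on balls of fixed radius turns the $L_2$ bound into a uniform one.
\end{proof}

By (\ref{ell}), the proposition applies to unit vectors of $E_\lambda$, after
division by a constant.

\subsection{The tautological form}

Suppose that $\nu=\nu(\lambda)>0$. Let $V_\lambda$ be the dual of the Hilbert
space $E_\lambda$, with its unitary action of $\Gamma$. For a tangent vector
$v$ of $\tilde X$ of type $(1,0)$, let $\ba_\lambda(v)\in V_\lambda$ be the
functional $\alpha\mapsto\nu^{-1/2}\alpha(v)$. This defines a $(1,0)$-form
$\ba_\lambda$ on $X$ with values in $V_\lambda$. If $(\alpha_i)$ is an
orthonormal basis of $E_\lambda$, its coordinates are the
$\nu^{-1/2}\alpha_i$.

\begin{lem}\label{taut}
Put $\varepsilon=\lambda^{1/8}/\nu$. Let $v,w$ be tangent vectors of type
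$(1,0)$ at a point of $\tilde X$.
\begin{enumerate}
\item $\int_X|\ba_\lambda|^2=1$.
\item For every $m$, $\|\ba_\lambda\|_{C^m}\le C_m$ and
$\|d\ba_\lambda\|_{C^m}\le C_m\varepsilon$.
\item $|\ba_\lambda(v)\wedge\ba_\lambda(w)|\le C\varepsilon|v||w|$.
\item For every unit vector $\xi\in V_\lambda$,
$\sum_{\gamma\in\Gamma}|\langle\gamma\ba_\lambda(v),\xi\rangle|^2
\le C|v|^2/\nu$.
\end{enumerate}
\end{lem}
\begin{proof}
Point 1 is the definition of the $\Gamma$-dimension. More generally, let $A$
be a bounded equivariant operator from $E_\lambda$ to $L_2$ forms. Then
\[
\int_X\sum_i|A\alpha_i|^2=\Tr(AA^*)=\Tr(A^*A)\le\|A\|^2\nu .
\]
Taking $A=\Delta^m$ and $A=\Delta^md$, we see that $\Delta^m\ba_\lambda$ and
$\Delta^md\ba_\lambda$ have $L_2$ norms on $X$ at most $1$ and
$\lambda^{1/2}$. Elliptic estimates hold for Hilbert-valued forms with the
same constants as for scalar ones. Since $\nu\le\nu(1)<\infty$, we have
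$\lambda^{1/2}\le C\varepsilon$, and point 2 follows.

The left side of point 3 is the supremum of
$\nu^{-1}|(\alpha\wedge\beta)(v,w)|$ over unit vectors
$\alpha,\beta\in E_\lambda$. So point 3 follows from \ref{wedge}.

There is a unit vector $\alpha\in E_\lambda$ such that
$\langle\ell,\xi\rangle=\ell(\alpha)$ for all $\ell\in V_\lambda$. Then
$\langle\gamma\ba_\lambda(v),\xi\rangle=\nu^{-1/2}\alpha(\gamma_*v)$, and
point 4 follows from (\ref{ell}).
\end{proof}

\subsection{Passage to the limit}

Call a unitary representation $V$ of $\Gamma$ \emph{tempered} if the norm on
$V$ of every element of $\C\Gamma$ is at most its norm on $l^2\Gamma$. Each
$V_\lambda$ is tempered, since it embeds in a multiple of $l^2\Gamma$. A
nonzero $V$-valued $(1,0)$-form $\ba$ has \emph{rank one} if
$|\ba(v)\wedge\ba(w)|=0$ for all $v,w$ at the same point.

\begin{lem}\label{limit}
Let $(\lambda_j)$ be a sequence with $\lambda_j^{1/8}/\nu(\lambda_j)\to0$, and
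let $\mathfrak U$ be a nonprincipal ultrafilter. There are a tempered
representation $V$ and a closed holomorphic $V$-valued $1$-form $\ba$ of rank
one on $X$ such that $|\ba_{\lambda_j}(v)|\to|\ba(v)|$ along $\mathfrak U$,
uniformly for $|v|\le1$.
\end{lem}
\begin{proof}
Let $V$ be the Hilbert ultraproduct of the $V_{\lambda_j}$; it is tempered.
Let $\ba(v)$ be the class of the sequence $\ba_{\lambda_j}(v)$. By the uniform
$C^m$ bounds and Taylor's formula, $\ba$ is smooth, its derivatives are the
limits of the derivatives, and the convergence of norms is uniform. Points
1--3 of \ref{taut} show that $\ba$ is nonzero, closed and of rank one. A
closed $(1,0)$-form is holomorphic.
\end{proof}

\section{Coverings which come from a curve}

\subsection{Reduction to a surface group}

\begin{defi}
We say that $\rho$ \emph{comes from a curve} if some finite \'etale covering
of $X$ has a fibration such that the fundamental group of a smooth fibre has
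finite image in $\Gamma$.
\end{defi}

Assume that this holds. By \ref{finite} we may replace $X$ by finite \'etale
coverings, so let $f:X\to B$ be such a fibration. The image $K\subset\Pi$ of
the fundamental group of a smooth fibre is normal, and $\Pi/K$ is the orbifold
fundamental group of $B$. Since $H=\rho(K)$ is finite, $\Pi/K$ is infinite.
It therefore has a surface group of finite index. After one more finite
covering we may suppose that $\Pi/K=\pi_1(B)$, with $B$ of genus at least~$1$.

Let $\tilde B\to B$ be the covering with group $\Gamma/H$. Then $f$ lifts to a
proper equivariant map $\tilde X\to\tilde B$.

\begin{lem}\label{vertical}
There is a smooth fibre $F$ of $f$ such that the restriction of any
$\alpha\in E_\lambda$ to the preimage of $F$ in $\tilde X$ is bounded
pointwise by $C\lambda^{1/8}\|\alpha\|$.
\end{lem}
\begin{proof}
Let $B'\to B$ be a double covering branched at two regular values of $f$. Then
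$B'$ has genus at least $2$, and $X'=X\times_BB'$ is a compact K\"ahler
manifold. The coverings $\tilde X'=\tilde X\times_BB'$ and
$\tilde B'=\tilde B\times_BB'$ are connected and infinite. By the $L_2$ index
theorem \cite{Ati}, $\tilde B'$ carries a nonzero holomorphic $L_2$ form of
degree $1$. Its pull-back $\beta$ to $\tilde X'$ is closed, bounded and $L_2$.

Choose a point of $\tilde B'$ where this form does not vanish, lying over a
regular value $b$ of $f$ which is not a branch point. Put $F=f^{-1}(b)$. Let
$\alpha'$ be the pull-back to $\tilde X'$ of a unit vector
$\alpha\in E_\lambda$. By (\ref{ell}) we can apply \ref{wedge} on
$\tilde X'$, and get $|\alpha'\wedge\gamma^*\beta|\le C\lambda^{1/8}$ for all
$\gamma\in\Gamma$. Along the compact fibre over the chosen point, $\beta$ is a
nowhere vanishing conormal form. The translates of this fibre map
isomorphically onto the components of the preimage of $F$. The lemma follows.
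\end{proof}

\subsection{The estimate}

\begin{prop}\label{curve}
If $\rho$ comes from a curve, then $\nu(\lambda)\le C\lambda^{1/12}$.
\end{prop}
\begin{proof}
We may take $\lambda$ small. Put $\sigma=\lambda^{1/12}$. Present $\Pi$ with
generators $k_i$, which are loops in $F$ generating $\pi_1(F)$, and generators
$g_l$, which lift the standard generators of $\pi_1(B)$. Let $r(g)$ be the
surface relator. Include among the relations those which express $r(g)$ and
the $g_lk_ig_l^{-1}$ as words in the $k_i$.

Consider the equivariant operator $R:\alpha\mapsto(p(\alpha)(k_i))_i$ on
$E_\lambda$. By \ref{vertical}, each of its scalar coordinates is a functional
of norm at most $C\lambda^{1/8}$. Hence
$\Tr(R^*R)=\Tr(RR^*)\le C\lambda^{1/4}$. Let $E'$ be the spectral subspace of
$R^*R$ for the interval $[0,\sigma^2]$. Then
\[
\nu(\lambda)-\dim_\Gamma E'\le C\lambda^{1/4}\sigma^{-2}=C\sigma .
\]

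Let $\alpha\in E'$ be a unit vector and $u=p(\alpha)$. We have
$|u(k_i)|\le\sigma$, and $\|\delta u\|\le C\sigma$ by \ref{periods}. Therefore
$|u(g_lk_ig_l^{-1})|\le C\sigma$. On the other hand
\[
u(g_lk_ig_l^{-1})=(1-g_lk_ig_l^{-1})\,u(g_l)+g_l\,u(k_i).
\]
For fixed $l$, the images of the $g_lk_ig_l^{-1}$ generate the finite group
$H$. So $u(g_l)$ is within $C\sigma$ of its average $\bar u(g_l)$ under $H$.
Put $\bar u(k_i)=0$. Then $\|u-\bar u\|\le C\sigma$.

We may regard $\bar u$ as a cellular $1$-cochain of $B$ with values in
$(l^2\Gamma)^H=l^2(\Gamma/H)$. Its coboundary $\delta_B\bar u=\bar u(r(g))$ has
norm at most $C\sigma$. Every cocycle of $\pi_1(B)$ is a cocycle of $\Pi$, so
\ref{periods} gives $\dist(\bar u,\ker\delta_B)\ge c-C\sigma\ge c/2$.

Thus $\alpha\mapsto\bar u$, followed by the projection onto
$(\ker\delta_B)^\perp$, is an equivariant isomorphism of $E'$ onto a closed
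subspace on which $\delta_B$ has norm at most $C\sigma$. Denote by $G^B_p$ the
spectral density functions of $\tilde B$. The comparison with cellular
cochains, (\ref{dual}) and (\ref{heat}) give
\[
\dim_\Gamma E'\le G^B_2(C\sigma^2)=G^B_1(C\sigma^2)\le C\sigma .\qedhere
\]
\end{proof}

\section{Forms of rank one with values in a Hilbert bundle}

In this section $V$ is a tempered representation of $\Gamma$, and $\ba$ is a
closed holomorphic $V$-valued $1$-form of rank one on $X$.

We use the factorization theorem of Mattei and Moussu \cite{MM}: \emph{if $w$
is a nonconstant germ of holomorphic function, there is a germ $g$, vanishing
at the origin, such that every germ $w'$ with $dw'\wedge dw=0$ is a
holomorphic function of $g$.}

\subsection{The Riemann surface of leaves}

On the universal covering $\hat X$, the form $\ba$ has a holomorphic primitive
$\Phi:\hat X\to V$. It is equivariant for an action of $\Pi$ on $V$ by affine
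isometries, whose linear part is the given representation.

\begin{lem}\label{leaves}
There are a connected noncompact Riemann surface $S$ with a holomorphic action
of $\Pi$, and equivariant holomorphic maps $g:\hat X\to S$ and
$\varphi:S\to V$, such that $g$ is surjective and $\Phi=\varphi\circ g$.
\end{lem}
\begin{proof}
We first factor $\Phi$ near a point $x$. The functions $\ell\circ\Phi$, for
$\ell\in V^*$, have proportional differentials. So they are all functions of
one germ $g$. Choose an arc $t\mapsto x(t)$ through $x$ with $g(x(t))=t^m$.
Testing against functionals, we see that the power series $\Phi(x(t))$ has the
form $\varphi(t^m)$, and then that $\Phi=\varphi\circ g$ near $x$.

We may take $\varphi$ injective. Indeed, choose $\ell$ and a coordinate $z$
such that $\ell(\varphi(z)-\varphi(0))=z^k$. Near $0$, the equality
$\varphi(z')=\varphi(z)$ forces $z'=\zeta z$ with $\zeta^k=1$. For each
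$\zeta$, it holds either identically or only at $z=0$. The $\zeta$ of the
first kind form a group, and we divide by it.

Let $\mathcal S$ be the set of injective holomorphic germs $(\C,0)\to V$, up
to reparametrization. An injective holomorphic map from a disc to $V$ defines
a chart of $\mathcal S$, by taking its germs at all points.

Suppose that $\varphi,\varphi'$ are two injective germs, and that $(0,0)$ is a
nonisolated point of the analytic set $\{\varphi(z)=\varphi'(z')\}$. This set
then contains a germ of curve. The curve projects injectively to both factors,
so it is the graph of a biholomorphism. Hence $\varphi$ and $\varphi'$ define
the same point of $\mathcal S$.

It follows that $\mathcal S$ is Hausdorff. It also follows that the class of
the injective germ $\varphi$ in $\Phi=\varphi\circ g$ depends only on $x$. We
obtain an equivariant holomorphic map $\hat X\to\mathcal S$. Let $S$ be its
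image, which is open and connected. The evaluation map $\varphi:S\to V$ is
holomorphic and nonconstant, so $S$ is not compact.
\end{proof}

\begin{prop}\label{alt}
Either $\ba$ vanishes on the fibres of a fibration of $X$, or $\ba$ takes its
values in a $\Gamma$-invariant line of $V$.
\end{prop}
\begin{proof}
We shall use the following remark twice. Let $\psi\not\equiv-\infty$ be a
plurisubharmonic function on $\hat X$ such that $\psi\circ\gamma-\psi$ is
constant for each $\gamma\in\Pi$. Then $dd^c\psi$ is an exact positive current
on $X$. Pairing it with $\omega^{n-1}$ shows that it is zero.

If the image of $\Pi$ in $\operatorname{Aut}(S)$ acts properly
discontinuously, $g$ descends to a nonconstant holomorphic map from $X$ to the
Riemann surface $\Pi\backslash S$. Its Stein factorization is a fibration, and
$\ba$ vanishes on the fibres.

Suppose that it does not. By the classification of Riemann surfaces with
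nondiscrete automorphism group, $S$ is $\C$, $\C^*$, the disc $\D$, the
punctured disc or an annulus. The action is cocompact, because $g$ is
surjective. The last two surfaces have compact automorphism groups, so they do
not occur.

\emph{The case $S=\C$ or $\C^*$.} Let $\tau$ be the form $dz$, respectively
$dz/z$. Every automorphism multiplies $\tau$ by a constant. Write
$d\varphi=\varphi'\tau$. The remark applies to
$\psi=\log|\varphi'\circ g|^2$. Away from the zeros of $\varphi'\circ g$, the
form $dd^c\psi$ is the pull-back of the Fubini--Study form. Hence $\varphi'$
takes its values in a line, which is invariant by equivariance.

\emph{The case $S=\D$.} We show that this is impossible. Let $G$ be the
closure of the image of $\Pi$ in $PSL_2(\R)$. It is not discrete. If
$G\ne PSL_2(\R)$, it normalizes a proper nonzero Lie subalgebra. So it
preserves a point of $\D$, a geodesic, or a point of the boundary. By
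cocompactness, only the last can happen. In the upper half plane model, $\Pi$
then acts by affine maps, and $\psi=-\log\operatorname{Im}g$ contradicts the
remark. Thus $G=PSL_2(\R)$.

With $\varphi'=d\varphi/dz$, equivariance reads
\begin{equation}\label{equiv}
\gamma\cdot\varphi'(z)=\gamma'(z)\,\varphi'(\gamma z),\qquad\gamma\in\Pi .
\end{equation}
In particular $\ker\rho$ preserves the nonzero form $d\varphi$. The closure of
its image is a normal subgroup of the simple group $G$, and no nonzero
$1$-form on $\D$ is invariant under $G$. So $\ker\rho$ acts trivially on $\D$,
and $\Gamma$ maps to $G$ with dense image.

By a theorem of Breuillard and Gelander \cite{BG}, every dense subgroup of a
connected semisimple real Lie group contains a dense free subgroup. Two
noncommuting elements of a free group generate a free group of rank two. Hence
there are $\gamma_1,\gamma_2\in\Gamma$ which generate a free group of rank two
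and whose images in $G$ are as close to the identity as we wish.

Fix $z$ with $\xi=\varphi'(z)\ne0$. By (\ref{equiv}), the operator
$M=\frac14(\gamma_1+\gamma_1^{-1}+\gamma_2+\gamma_2^{-1})$ moves $\xi$ as
little as we wish. But the norm of $M$ on $l^2\Gamma$ is $\sqrt3/2$, the
spectral radius of the $4$-regular tree. This contradicts the assumption that
$V$ is tempered.
\end{proof}

\subsection{Forms with values in a line bundle}

We need the structure theorem for Green--Lazarsfeld sets, due to Simpson
\cite{Sim} in the projective case and to Wang \cite{Wan} in the K\"ahler case
(see also \cite{Cam}): \emph{for each $k$, the set $\Sigma_k$ of characters
$\chi:\Pi\to\C^*$ with $\dim H^1(X,\C_\chi)\ge k$ is a finite union of
translates of subtori by torsion points.} The next lemma is a standard
consequence; compare \cite{GL}, \cite{Bea}.

\begin{lem}\label{untwist}
Let $\theta\ne0$ be a holomorphic $1$-form with values in the flat line bundle
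of a unitary character $\chi$. On some finite \'etale covering of $X$, there
is an ordinary holomorphic $1$-form $\eta\neq0$ with $\eta\wedge\theta=0$.
\end{lem}
\begin{proof}
If $\chi$ has finite order, take $\eta=\theta$ on the covering defined by
$\ker\chi$. Otherwise let $k=\dim H^1(X,\C_\chi)$. A component of $\Sigma_k$
through $\chi$ has positive dimension, and $\chi$ is not in the closed set
$\Sigma_{k+1}$. So there is a holomorphic $1$-form $\eta\ne0$ on $X$ with the
following property. If $d$ denotes the flat connection of $\chi$, the unitary
connections $d+t(\bar\eta-\eta)$ have first Betti number $k$ for all small
real $t$.

By the Hodge decomposition and semicontinuity, their spaces of holomorphic
$1$-forms have constant dimension. Hence $\theta$ extends to a smooth family
of $(1,0)$-forms with $\db\theta_t+t\bar\eta\wedge\theta_t=0$.
Differentiating at $t=0$, we find that $\bar\eta\wedge\theta$ is $\db$-exact.
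The forms $\eta$ and $\bar\theta$ are closed, so
\[
\int_X\bar\eta\wedge\theta\wedge\eta\wedge\bar\theta\wedge\omega^{n-2}=0 .
\]
This integral is a nonzero multiple of $\|\eta\wedge\theta\|^2$.
\end{proof}

\subsection{Test cycles}

On a complex manifold of dimension $m$, a real $(m-1,m-1)$-form $\Psi$ is
\emph{semipositive} if $i\sigma\wedge\bar\sigma\wedge\Psi\ge0$ for every
covector $\sigma$ of type $(1,0)$. It is \emph{definite} at a point if the
inequality is strict there for all $\sigma\neq0$.

\begin{defi}
A \emph{test cycle} for $\ba$ consists of a compact complex manifold $Y$ of
dimension $m\ge1$, a holomorphic map $h:Y\to X$, a smooth closed semipositive
$(m-1,m-1)$-form $\Psi$ on $Y$, and a smooth section $v$ of $h^*T^{1,0}_X$
defined near the support of $\Psi$, such that:
\begin{enumerate}
\item $\ba(v)$ vanishes nowhere on the support of $\Psi$.
\item $\Psi$ is definite along finitely many loops, with a common base point,
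whose images generate an infinite subgroup of $\Gamma$.
\end{enumerate}
\end{defi}

\begin{prop}\label{test}
If $\rho$ does not come from a curve, $\ba$ has a test cycle.
\end{prop}
\begin{proof}
Suppose first that, on some finite \'etale covering $X_1$, the form $\ba$
vanishes on the fibres of a fibration $f$. Over a small disc of regular values
write $\ba=s\,f^*dz$. As $\ba$ is closed, $s$ is flat along the fibres. So $s$
vanishes nowhere on a general fibre $Y$. Take $\Psi=\omega^{n-2}|_Y$, and take
for $v$ a smooth lift of $\partial/\partial z$. Condition 2 holds because
$\rho$ does not come from a curve.

Suppose now that there is no such fibration. By \ref{alt}, $\ba$ is a form
$\theta$ with values in a unitary flat line bundle. Let $\eta$ be given by
\ref{untwist}, on a finite \'etale covering $X_1$. Let $A$ be the quotient of
the Albanese torus of $X_1$ by the largest subtorus on which $\eta$ vanishes,
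and let $q:X_1\to A$ be the natural map. Then $\eta$ is pulled back from $A$.
If $q(X_1)$ were a curve, $\eta$ and hence $\theta$ would vanish on the fibres
of a fibration. So $\dim q(X_1)\ge2$.

Let $Z\subset X_1$ be the union of the zero sets of $\theta$ and $\eta$. We
claim that $q(Z)$ is finite. Near any point, the primitives of $\theta$ and
$\eta$ are nonconstant functions of a single germ $g$. On each local component
of $Z$ one of these primitives is constant. Then $g$ is constant there, and so
is the other primitive. Thus $\eta$ pulls back to zero on a K\"ahler
resolution $Z'$ of any component of $Z$. The image of the Albanese torus of
$Z'$ is therefore a subtorus on which $\eta$ vanishes, and $q$ is constant on
$Z'$. This proves the claim.

The union of $q^{-1}(q(Z))$ and of the set where $q$ has rank at most $1$ is a
proper analytic subset. Choose loops avoiding it which generate $\pi_1(X_1)$.
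Choose disjoint balls around the points of $q(Z)$ whose closures avoid the
images of these loops. In such a ball, a flat K\"ahler form on $A$ is
$dd^c|z|^2$. Replace it by $dd^c\kappa(|z|^2)$, where $\kappa$ is smooth and
convex, vanishes near $0$, and has derivative $1$ near the boundary of the
ball. We obtain a closed semipositive $(1,1)$-form $\omega_A$ which vanishes
near $q(Z)$.

Take $Y=X_1$ and $\Psi=q^*\omega_A\wedge\omega^{n-2}$. Along the loops
$q^*\omega_A$ has rank at least $2$, so $\Psi$ is definite there. The support
of $\Psi$ avoids $Z$. On $X_1\setminus Z$, choose a smooth field $v$ with
$\eta(v)=1$. Then $\theta=\theta(v)\eta$, so $\theta(v)$ does not vanish.
\end{proof}

\section{Positivity theorem}

\subsection{Almost invariant lines}

\begin{prop}\label{bound}
In the situation of \ref{limit}, suppose that $\ba$ has a test cycle. Then
$\nu(\lambda_j)\le C\lambda_j^{1/16}$ for all $j$ in some set of
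$\mathfrak U$.
\end{prop}
\begin{proof}
Let $(Y,h,\Psi,v)$ be a test cycle. Write $\lambda=\lambda_j$,
$\nu=\nu(\lambda)$ and $\varepsilon=\lambda^{1/8}/\nu$. For $j$ in a set of
$\mathfrak U$, the section $s=\ba_\lambda(v)$ satisfies $c\le|s|\le C$ on a
fixed neighbourhood of the support of $\Psi$. Put $u=s/|s|$. Let $Du$ be the
component of $du$ orthogonal to $u$, and let $D'u$, $D''u$ be its parts of
type $(1,0)$ and $(0,1)$.

We have $\db s=(\db\ba_\lambda)(v)+\ba_\lambda(\db v)$. By point 2 of
\ref{taut}, the first term has norm at most $C\varepsilon$. By point 3, so
does the component of the second term orthogonal to $s$. Hence
$|D''u|\le C\varepsilon$.

Since $|u|=1$, the form $\langle du,u\rangle$ is purely imaginary. As the
connection is flat,
\[
i\langle Du\wedge Du\rangle=i\langle du\wedge du\rangle
=-d\bigl(i\langle du,u\rangle\bigr).
\]
The $(1,1)$-part of the left side is the sum of the semipositive form
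$i\langle D'u\wedge D'u\rangle$ and the seminegative form
$i\langle D''u\wedge D''u\rangle$. Multiply by the closed form $\Psi$ and
integrate:
\[
\int_Yi\langle D'u\wedge D'u\rangle\wedge\Psi
=-\int_Yi\langle D''u\wedge D''u\rangle\wedge\Psi\le C\varepsilon^2 .
\]
So $\int_U|Du|^2\le C\varepsilon^2$ on a fixed neighbourhood $U$ of the loops
of condition 2.

Let $g_1,\dots,g_r\in\Gamma$ be the images of these loops. On the
$\Gamma$-covering of $U$, let $P(x)$ be the orthogonal projector of
$V_\lambda$ onto $\C u(x)$. We regard $P$ as a function with values in the
Hilbert--Schmidt operators. It satisfies $P(\gamma x)=\gamma P(x)\gamma^{-1}$
and $|dP|\le C|Du|$. Fix a smooth connected relatively compact domain in this
covering which contains a small ball $B_0$ and its translates $g_iB_0$. The
Poincar\'e inequality on this domain gives
\[
\sum_i\int_{B_0}|P(g_ix)-P(x)|^2\le C\varepsilon^2 .
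\]
Hence there is a point $x\in B_0$ with
$|g_iP(x)g_i^{-1}-P(x)|\le C\varepsilon$ for all $i$.

Put $\xi=u(x)$. If $\gamma$ is a word of length at most $l$ in the
$g_i^{\pm1}$, the triangle inequality gives
\[
2\bigl(1-|\langle\gamma\xi,\xi\rangle|^2\bigr)
=|\gamma P(x)\gamma^{-1}-P(x)|^2\le (Cl\varepsilon)^2 .
\]
The $g_i$ generate an infinite group, so these words represent at least $l+1$
distinct elements. Consequently there are at least $c/\varepsilon$ elements
$\gamma\in\Gamma$ with $|\langle\gamma\xi,\xi\rangle|^2\ge1/2$.

On the other hand, point 4 of \ref{taut} and the bound $|s|\ge c$ give
$\sum_\gamma|\langle\gamma\xi,\xi\rangle|^2\le C/\nu$. Therefore
$\nu\le C\varepsilon=C\lambda^{1/8}/\nu$.
\end{proof}

\subsection{Decay of the spectral density}

\begin{theo}\label{main}
Let $\tilde X$ be a Galois covering of a compact K\"ahler manifold. There is a
constant $C$ such that $N_1(\lambda)\le C\lambda^{1/16}$ for $0<\lambda\le1$.
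\end{theo}
\begin{proof}
By (\ref{heat}) and (\ref{reduc}), it is enough to bound $\nu$. If $\rho$
comes from a curve, this is \ref{curve}. Suppose that it does not, and that
$\nu(\lambda_j)/\lambda_j^{1/16}\to\infty$ along some sequence. Then
$\lambda_j^{1/8}/\nu(\lambda_j)\to0$, and \ref{limit} provides a form $\ba$.
By \ref{test} it has a test cycle. Now \ref{bound} contradicts the choice of
the sequence.
\end{proof}

\begin{coro}
Let $\tilde X$ be a Galois covering of a compact K\"ahler surface.
\begin{enumerate}
\item $N_k(\lambda)\le C\lambda^{1/16}$ for all $k$ and $0<\lambda\le1$. In
particular $\alpha_p(\tilde X)\ge1/8$ for all $p$.
\item On forms of any degree or bidegree,
$\Tr e^{-t\Delta}-\dim_\Gamma\ker\Delta=O(t^{-1/16})$ as $t\to\infty$.
\item The de Rham complex of $\tilde X$ and the Dolbeault complexes of the
bundles $\Omega^p$ are of determinant class.
\end{enumerate}
\end{coro}
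\begin{proof}
By (\ref{dual}), $G_4=G_1=N_0$ and $G_3=G_2\le N_1$. This gives point~1. The
Dolbeault Laplacian is $\Delta/2$, and the $(p,q)$-forms are a direct summand
of the $(p+q)$-forms. So the bound holds in each bidegree. Integration by
parts gives
\[
\int_{(0,1]}e^{-t\lambda}\,dN_k(\lambda)=O(t^{-1/16}),\qquad
\int_{(0,1]}|\log\lambda|\,dN_k(\lambda)
=\int_0^1N_k(\lambda)\frac{d\lambda}\lambda<\infty .
\]
The first estimate is point 2, since the rest of the spectrum contributes
$O(e^{-t})$. The second is the definition of determinant class.
\end{proof}

The invariant $\alpha_2$ of a covering depends only on the homomorphism
$\rho$, because it is computed by the operator $\delta$ of any finite
presentation. Theorem \ref{main} therefore restricts K\"ahler groups.

\begin{coro}
Let $\Pi$ be the fundamental group of a compact K\"ahler manifold. For every
quotient $\Gamma$ of $\Pi$, the second Novikov--Shubin invariant of $\Pi$ with
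coefficients in $l^2\Gamma$ is at least $1/8$. In particular
$\alpha_2(\Pi)\ge1/8$.
\end{coro}

\end{document}
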